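\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Cl}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem*{Rem*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Low}{\operatorname{Low}}
\newcommand{\cH}{\mathcal H}

\title{Spanning universality in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph on $n$ vertices is $\Delta$-universal if it contains every $n$-vertex graph of maximum degree at most $\Delta$. Allen, B\"ottcher, H\`an, Kohayakawa and Person showed that, for $\Delta\geq 3$, a $(p,\beta)$-bijumbled graph of minimum degree at least $pn/2$ is $\Delta$-universal once $\beta\leq \eps p^{(3\Delta+1)/2}n$. Morris conjectured that $\beta\leq \eps p^{\Delta}n$ is enough, which is the condition under which one knows how to find a single $K_{\Delta+1}$. We prove this conjecture by a short and elementary argument. We also show that $\beta\leq \eps p^{(\Delta+1)/2}n$ suffices for spanning bipartite graphs of bounded degree whose degrees on one side are at most $\Delta$. This is best possible up to the value of $\eps$.
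\end{abstract}

\section{Introduction}

How evenly do the edges of a sparse graph have to be spread before it is bound to contain a given subgraph? The usual way to measure this goes back to Thomason \cite{thomason}. A graph $G$ is \emph{$(p,\beta)$-bijumbled} if
\[
\big|e(X,Y)-p|X||Y|\big|\leq \beta\sqrt{|X||Y|}\qquad\text{for all }X,Y\subseteq V(G),
\]
where $e(X,Y)$ counts the pairs $(x,y)\in X\times Y$ with $xy\in E(G)$. The main examples are the \emph{$(n,d,\lambda)$-graphs}, that is, the $d$-regular graphs on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. By the expander mixing lemma they are $(d/n,\lambda)$-bijumbled. The survey of Krivelevich and Sudakov \cite{KS} gives an introduction to the subject.

For cliques, a simple induction shows that a $(p,\beta)$-bijumbled graph on $n$ vertices contains $K_r$ if $\beta\leq \eps p^{r-1}n$ for a small constant $\eps=\eps(r)$. Alon \cite{alon} proved that this is sharp for $r=3$. Whether it is sharp for $r\geq4$ is a well-known open problem, see Conlon's survey \cite{conlon}.

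Spanning subgraphs have proved much harder to find. That $\lambda\leq \eps d$ forces a Hamilton cycle was established only recently, by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}. Krivelevich, Sudakov and Szab\'o \cite{KSSz} conjectured that $\lambda\leq\eps d^2/n$ forces a triangle-factor when $3$ divides $n$. There was progress on this and on larger cliques in \cite{ABHKPpowers,HKMPcliques}, and Nenadov \cite{nenadov} came within a factor of $\log n$ of the conjecture. It was settled by Morris \cite{morris}, who proved that $\beta\leq\eps p^{r-1}n$ and minimum degree $\Omega(pn)$ force a $K_r$-factor for every $r\geq3$ dividing $n$.

\subsection{Universality in pseudorandom graphs}

A $K_{\Delta+1}$-factor is only one graph of maximum degree $\Delta$, and it is natural to ask for all the others as well.

\begin{Def*}
A graph on $n$ vertices is \emph{$\Delta$-universal} if it contains a copy of every $n$-vertex graph of maximum degree at most $\Delta$.
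\end{Def*}

Morris \cite{morris} conjectured that the condition for a $K_{\Delta+1}$-factor already gives universality: for all $\Delta\geq2$ and $c>0$ there should be $\eps>0$ such that every $(p,\beta)$-bijumbled graph with minimum degree at least $cpn$ and $\beta\leq\eps p^\Delta n$ is $\Delta$-universal. He deduced the case $\Delta=2$ from his theorem and the work of Han, Kohayakawa, Morris and Person \cite{HKMPtwo}. For $\Delta\geq3$, the best result we know of comes from the sparse blow-up lemma of Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP}, and requires
\[
\beta\leq \eps p^{(3\Delta+1)/2}n .
\]
For the binomial random graph, the analogous question has lately seen great progress through the container method \cite{CMMR}. Those arguments use the independence of the edges and do not apply to a given bijumbled graph.

We prove Morris's conjecture in a stronger form, which needs only a lower bound on $e(X,Y)$ and takes the structure of the target graph into account.

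\begin{Def*}
A graph $G$ is \emph{$(p,m)$-dense} if $e(X,Y)\geq p|X||Y|$ for all $X,Y\subseteq V(G)$ with $|X||Y|\geq m$.

Let $\cH(n,D,a,b)$ be the family of $n$-vertex graphs $H$ of maximum degree at most $D$ that have an independent set $I$ such that every vertex of $I$ has degree at most $b$, and $H-I$ has maximum degree at most $a$.
\end{Def*}

\begin{restatable}{Th}{main}\label{main}
Let $a,b,D$ be integers with $0\leq a\leq b$ and $b,D\geq 2$, and let $c>0$. There exists $\eps>0$ such that the following holds whenever $0<p\leq 1$ and $p^bn\geq 1/\eps$. Every $(p,\eps p^{a+b-1}n^2)$-dense graph on $n$ vertices with minimum degree at least $cpn$ contains every graph in $\cH(n,D,a,b)$.
\end{restatable}

If $H$ has maximum degree at most $\Delta$ and $I$ is a maximal independent set, then every vertex outside $I$ has a neighbor in $I$, so $H\in\cH(n,\Delta,\Delta-1,\Delta)$. If $H$ is bipartite, we can take $a=0$. Together with Lemma~\ref{jumbled}, which passes from bijumbled graphs to dense ones, this gives the following.

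\begin{Cor}\label{cor}
For all integers $D\geq\Delta\geq2$ and every $c>0$ there exists $\eps>0$ such that the following holds. Let $0<p\leq1$, and let $G$ be a $(p,\beta)$-bijumbled graph on $n$ vertices with minimum degree at least $cpn$.
\begin{itemize}
\item[(i)] If $\beta\leq\eps p^\Delta n$, then $G$ is $\Delta$-universal. In particular, every $(n,d,\lambda)$-graph with $d\geq1$ and $\lambda\leq\eps d^\Delta/n^{\Delta-1}$ is $\Delta$-universal.
\item[(ii)] If $\beta\leq \eps p^{(\Delta+1)/2}n$, then $G$ contains every $n$-vertex bipartite graph whose degrees are at most $\Delta$ on one side and at most $D$ on the other.
\end{itemize}
\end{Cor}

\begin{Rem*}
Part (i) is sharp for $\Delta=2$ by \cite{alon}. For $\Delta\geq3$, a smaller exponent would improve the known condition for a single $K_{\Delta+1}$. Part (ii) is sharp for every $\Delta$, provided that $D>(\Delta-1)!$. Indeed, for a prime power $q$, the projective norm graph of Alon, R\'onyai and Szab\'o \cite{ARS} has $n=q^{\Delta-1}(q-1)$ vertices, is $(q^{\Delta-1}-1)$-regular (with loops) and contains no $K_{\Delta,(\Delta-1)!+1}$. Its non-trivial eigenvalues have absolute value at most $q^{(\Delta-1)/2}$, see \cite{szabo}. After deleting the loops, it is $(p,\beta)$-bijumbled with $p=(1+o(1))/q$ and $\beta=(1+o(1))p^{(\Delta+1)/2}n$.
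\end{Rem*}

The proof is built on an idea which Dragani\'c, Krivelevich and Nenadov \cite{DKN} used to bound size-Ramsey numbers of short subdivisions. They embed vertices one at a time. When an embedded vertex loses its expansion, they discard it and embed it again, but its old image stays occupied. As the occupied set only grows, all the discarded images are bad with respect to one and the same set, and a robustness lemma shows that no set makes many vertices bad.

For us the objects that go bad are tuples of vertices with too few unoccupied common neighbors. Density only tells us that such tuples are rare, so we choose the images at random and obtain the robustness lemma from a union bound over all sets. We then use the same discarding argument to make the embedding spanning, by treating each violation of Hall's condition in the last step as one more defect to be repaired. Morris's theorem is not used, so we also get a short new proof of it.

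Several other ingredients are borrowed. Greedy embedding under a lower density condition appears in the work of Graham, R\"odl and Ruci\'nski \cite{GRR}. Finishing with a matching on far-apart vertices goes back to Alon and F\"uredi \cite{AF} and to the blow-up lemma \cite{KSS}. Our repair steps are in the spirit of Moser--Tardos resampling \cite{MT} and cuckoo hashing \cite{PR}.

\medskip
\noindent\textbf{Notation.} We write $N(v)$ for the neighborhood of $v$ in the host graph $G$, and $N_H(x)$ for the neighborhood of $x$ in the target graph $H$. Distances are always measured in $H$. When $G$ and $p$ are fixed and $W\subseteq V(G)$, we put
\[
\Low(W)=\{v\in V(G): |N(v)\cap W|<p|W|\}.
\]

\section{Preliminaries}

Density enters the proof only through the following observation.

\begin{Lemma}\label{low}
If $G$ is $(p,m)$-dense and $W\subseteq V(G)$ is non-empty, then $|\Low(W)|\leq m/|W|$.
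\end{Lemma}
\begin{proof}
If $X=\Low(W)$ is non-empty, then $e(X,W)<p|X||W|$, and hence $|X||W|<m$.
\end{proof}

The next lemma shows that Corollary~\ref{cor} follows from Theorem~\ref{main}, applied with $p/2$ in place of $p$.

\begin{Lemma}\label{jumbled}
For all integers $a\geq0$, $b\geq2$ and all $c,\eps>0$ there exists $\eps_1>0$ with the following property. Let $0<p\leq1$, and let $G$ be a $(p,\beta)$-bijumbled graph on $n$ vertices with minimum degree at least $cpn$ and $\beta\leq\eps_1p^{(a+b+1)/2}n$. Then $G$ is $(p/2,\eps(p/2)^{a+b-1}n^2)$-dense, and $(p/2)^bn\geq1/\eps$.
\end{Lemma}
\begin{proof}
If $|X||Y|\geq4\beta^2/p^2$, then $e(X,Y)\geq p|X||Y|/2$. Since $4\beta^2/p^2\leq4\eps_1^2p^{a+b-1}n^2$, the first assertion holds for small $\eps_1$.

For the second, fix a vertex $v$. If $p\leq1/2$, then $X=\{v\}$ and $Y=N(v)$ give $\beta^2\geq|N(v)|/4\geq cpn/4$, so $p^bn\geq p^{a+b}n\geq c/(4\eps_1^2)$. If $p>1/2$, then $X=Y=\{v\}$ give $1/2\leq\beta\leq\eps_1n$, so $p^bn\geq2^{-b-1}/\eps_1$. In both cases it is enough to take $\eps_1$ small.
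\end{proof}

Finally, we bring the target graph into a convenient form.

\begin{Lemma}\label{prepare}
For all $a,b,D$ as in Theorem~\ref{main} there exist $D'\geq b$ and $\gamma>0$ such that the following holds for large $n$. Every graph in $\cH(n,D,a,b)$ is a spanning subgraph of a graph $H$ of maximum degree at most $D'$ that has a vertex partition $A\cup I$ and sets $Z\subseteq A$, $Y\subseteq I$ for which:
\begin{itemize}
\item[(H1)] $I$ is independent, every vertex of $I$ has exactly $b$ neighbors, and $H[A]$ has maximum degree at most $a$.
\item[(H2)] $|Y|,|Z|\geq\gamma n$, and any two vertices of $Y\cup Z$ are at distance at least $5$.
\end{itemize}
\end{Lemma}
\begin{proof}
Extend the given independent set to a maximal one, $I$, and let $A$ be its complement. The added vertices have no neighbor in the original set, so their degrees are at most $a\leq b$. We have $|I|\geq n/(D+1)$. If $|A|<n/(4D+4)$, then $I$ contains at least $3n/4$ isolated vertices, and we move $\lfloor n/2\rfloor$ of them to $A$. In either case we now have $|A|,|I|\geq n/(4D+4)$.

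As long as some $y\in I$ has degree less than $b$, join it to a non-neighbor in $A$ that has at most $8b(D+1)$ neighbors in $I$. There are never more than $bn$ edges between $A$ and $I$, so at least half of the vertices of $A$ have this property, and for large $n$ one of them is not adjacent to $y$. The resulting graph satisfies (H1) and has maximum degree at most $D'=8b(D+1)+b+1$. Since $|A|,|I|\geq n/D'$ and a ball of radius $4$ has at most $2D'^4$ vertices, we can choose $Y$ and $Z$ greedily, with $\gamma=1/(10D'^5)$.
\end{proof}

\section{The Proof}

We first describe a randomized embedding algorithm and establish its basic properties. We then prove the robustness lemma, and use it in Section~\ref{final} to show that the algorithm succeeds.

Fix $a,b,D,c$ as in Theorem~\ref{main}. By Lemma~\ref{prepare} it is enough to embed a graph $H$ with (H1) and (H2), and from now on we write $D$ for the constant $D'$ of that lemma. Put
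\[
\delta=\min\Big\{\frac c2,\ \frac{\gamma}{50D^5}\Big\},
\]
and choose $\eps>0$ so small that Lemma~\ref{prepare} applies to all $n\geq1/\eps$ and
\begin{equation}\label{eps}
2^{D+5}D^5\,\eps/\delta^2\leq 8^{-1/\delta}.
\end{equation}
Let $G$ be as in the theorem, and let $V=V(G)$. Define
\[
t_j=\delta p^jn,\qquad m=\eps p^{a+b-1}n^2=\frac{\eps}{\delta^2}\,t_a\,t_{b-1},\qquad M=\Big\lceil\frac{\delta^2n^2}{m}\Big\rceil .
\]
Note that $t_0\geq t_1\geq\dots\geq t_b\geq\delta/\eps\geq D$, and that $M\leq2\delta^2n^2/m$.

The algorithm maintains a partial map $\varphi$ from $V(H)$ to $V$, and we call the vertices in its domain \emph{embedded}. For $W\subseteq V$ and a set $J$ of embedded vertices, write
\[
W(J)=W\cap\bigcap_{x\in J}N(\varphi(x)),
\]
so that $W(\varnothing)=W$. The algorithm also maintains a set $F\subseteq V$ of \emph{fresh} vertices. No vertex is ever added to $F$. A vertex of $I\setminus Y$ will be embedded together with the last of its neighbors, while $Y$ is saved for a final matching.

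\begin{Def}
To \emph{discard} an embedded vertex $x\in A$ is to remove $x$ and all its neighbors in $I$ from the domain of $\varphi$. To \emph{evict} an embedded vertex $u$ is to discard $u$ if $u\in A$, and to discard one neighbor of $u$ if $u\in I$.
\end{Def}

If the final matching is obstructed by some vertices of $G$, we will cover them by \emph{pinning} vertices of $Z$ onto them. A pinned vertex stays pinned until it is discarded. Its image is not chosen at random, and may have few fresh neighbors. To detect this, the algorithm \emph{blames} the image whenever the pinned vertex is involved in a failure.

\begin{Def}
A pinned vertex is \emph{critical} if its image has been blamed $M$ times. The \emph{protected set} $P\subseteq V$ consists of the current images of all embedded vertices at distance at most $3$ from a critical vertex.
\end{Def}

Neighbors of critical vertices will be allowed to use any vertex outside $P$, even if this means evicting its occupant. Here is the algorithm. All choices that are not said to be random are made by some fixed rule.

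\begin{itemize}
\item[1)] Let $\varphi$ be the empty map, let $F:=V$, and set three counters $f,s,r$ to $0$.

\item[2)] If $f+s+r>10D^2\delta n$, abort. If all of $A$ is embedded, go to Step 5. Otherwise take a vertex $x\in A$ that is not embedded. Let $K$ be the set of neighbors of $x$ in $I\setminus Y$ all of whose other neighbors are embedded. For each $u\in K\cup\{x\}$, let $J_u$ be the set of embedded neighbors of $u$, and put
\[
C_u=\begin{cases}(V\setminus P)(J_u)&\text{if $u$ is adjacent to a critical vertex,}\\ F(J_u)&\text{otherwise.}\end{cases}
\]

\item[3)] \emph{Failure.} If $|C_u|<t_{|J_u|}$ for some $u\in K\cup\{x\}$, fix one such $u$ and do the following. Increase $f$ by $1$. Discard all vertices of $J_u$ that are not pinned. If $J_u$ contains a pinned vertex that is not critical, blame its image. Return to Step 2.

\item[4)] \emph{Placement.} Otherwise choose $\varphi(x)$ uniformly at random from
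\[
C_x\setminus\bigcup_{y\in K}\Low(C_y),
\]
and give the vertices $y\in K$ distinct images $\varphi(y)\in C_y\cap N(\varphi(x))$. Remove the new images from $F$. Then, for each new image in turn, if it is also the image of a vertex that was embedded earlier and is still embedded, evict that vertex. Return to Step 2.

\item[5)] \emph{Matching.} Let $L\subseteq V$ be the set of vertices which are not images under $\varphi$. Form a bipartite graph between $Y$ and $L$ by joining each $y\in Y$ to the vertices of $L(N_H(y))$. If it has a perfect matching, use it to extend $\varphi$ to $Y$, and stop. Otherwise take non-empty sets $S\subseteq Y$ and $T\subseteq L$ with $|S|+|T|=|Y|+1$ and no edges between them.
\begin{itemize}
\item[(a)] If $|S|,|T|\geq\delta n$, abort.
\item[(b)] Otherwise, if $|S|\leq|T|$, increase $s$ by $|S|$. Remove $L\setminus T$ from $F$, and discard all neighbors of the vertices in $S$.
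\item[(c)] Otherwise increase $r$ by $|T|$. For each $w\in T$, take a vertex $z\in Z$ that has never been pinned, and discard all vertices of $A$ at distance at most $2$ from $z$, including $z$ itself. Then set $\varphi(z):=w$, declare $z$ pinned and remove $w$ from $F$.
\end{itemize}
Return to Step 2.
\end{itemize}

A \emph{round} is a pass from Step 2 to the next return to Step 2. A round increases $f+s+r$ by at most $\delta n$, so at all times
\begin{equation}\label{budget}
f+s+r\leq11D^2\delta n.
\end{equation}
By (H2), every vertex of $H$ has at most one neighbor in $Y\cup Z$. In particular, $J_u$ contains at most one pinned vertex, and no neighbor of a vertex of $Y$ is ever pinned.

\begin{Lemma}\label{valid}
Every step can be carried out. At the start of each round, $\varphi$ is an embedding of the subgraph of $H$ induced by its domain, no vertex of $Y$ is embedded, a vertex of $I\setminus Y$ is embedded if and only if all its neighbors are, and $F$ contains no image. Moreover, the random choice in Step~4 is made from a set of size at least $t_a/2$.
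\end{Lemma}
\begin{proof}
The stated properties hold initially, and they are preserved when a vertex is discarded or when $F$ shrinks. Suppose that they hold at the start of a round. In Step 2, no neighbor of $x$ in $I$ is embedded, so $J_x\subseteq A$ and $|J_x|\leq a$. For $y\in K$ we have $J_y=N_H(y)\setminus\{x\}$, which has size $b-1$.

If we reach Step 4, then $|C_x|\geq t_a$ and $|C_y|\geq t_{b-1}$ for all $y\in K$. By Lemma~\ref{low} and \eqref{eps}, at most $Dm/t_{b-1}\leq t_a/2$ vertices are excluded from $C_x$. For each remaining choice, every set $C_y\cap N(\varphi(x))$ has size at least $t_b\geq D\geq|K|$, so distinct images for $K$ exist. The extended map sends edges to edges, and the evictions make it injective again.

In Step 5 the embedded vertices are exactly those outside $Y$, so $|L|=|Y|$. If there is no perfect matching, the sets $S$ and $T$ exist by Hall's theorem. In (c) we do not run out of vertices of $Z$, since $r\leq\gamma n$ by \eqref{budget}. When $z$ is pinned, it has no embedded neighbor and $w$ is not an image. Each neighbor of $z$ in $I$ has another neighbor, as $b\geq2$, and that one has just been discarded. Thus all the properties are preserved.
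\end{proof}

The next lemma shows that, as long as the algorithm runs, the repairs do little damage.

\begin{Lemma}\label{counts}
The following hold at all times.
\begin{itemize}
\item[(i)] Pinned vertices are discarded only in evictions, and no vertex of $G$ is blamed more than $M$ times.
\item[(ii)] There have been at most $D(D+2)f$ evictions, and at most $28D^4\delta n$ discards in total.
\item[(iii)] $|F|\geq\delta n$ and $|P|\leq t_{a+b-1}$.
\item[(iv)] Step 4 has been executed at most $n$ times.
\end{itemize}
In particular, the algorithm terminates.
\end{Lemma}
\begin{proof}
Step 3 does not discard pinned vertices. A vertex that leaves the domain in Step 5 is at distance at most $3$ from a vertex of $Y\cup Z$ that is not pinned at that moment. By (H2), it is neither pinned nor adjacent to a pinned vertex. This proves the first half of (i).

An evicted vertex has its image outside $P$, because fresh vertices are not images. So it is at distance at least $4$ from all critical vertices. Everything that leaves the domain in this eviction is at distance at most $2$ from it, and hence is neither critical nor adjacent to a critical vertex. We conclude that a critical vertex keeps its image forever, and that its neighbors can leave the domain only in Step 3. As the image of a critical vertex is never blamed again, (i) follows.

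Each eviction is caused by giving an image to a neighbor of a critical vertex. There are at most $f$ critical vertices, and hence at most $Df$ such neighbors. One of them needs a further image only after it has left the domain in Step 3, and each failure removes at most $D(D+1)$ vertices from the domain. So there are at most $Df+D(D+1)f=D(D+2)f$ evictions. Adding up the discards in Steps 3, 4, 5(b) and 5(c), we get at most
\[
Df+D(D+2)f+Ds+(D^2+1)r\leq(D^2+3D)(f+s+r)\leq28D^4\delta n
\]
by \eqref{budget}. This proves (ii).

A discard removes at most $D+1$ vertices from the domain. Therefore, before the final matching, images are assigned at most $n-|Y|+42D^5\delta n\leq n$ times, which gives (iv). Each assignment removes at most one vertex from $F$, and Step 5(b) removes at most $|L\setminus T|=|S|-1$ vertices. Hence
\[
|F|\geq\gamma n-42D^5\delta n-s\geq\delta n.
\]
There are at most $f/M$ critical vertices, and a ball of radius $3$ has at most $2D^3$ vertices. By \eqref{budget} and \eqref{eps},
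\[
|P|\leq\frac{2D^3f}{M}\leq\frac{22D^5m}{\delta n}=\frac{22D^5\eps}{\delta^2}\,t_{a+b-1}\leq t_{a+b-1},
\]
and (iii) follows. Finally, every round either executes Step 4 or increases $f+s+r$.
\end{proof}

We now come to the robustness lemma. By a \emph{placement} we mean one random choice of $\varphi(x)$ in Step 4. Thus every embedded vertex of $A$ which is not pinned owes its current image to a placement. When the vertex is discarded, we say that this placement is \emph{undone}. A placement is undone at most once.

\begin{Def}
Let $W\subseteq V$. A placement of $x$ is \emph{$W$-exceptional} if there is a set $J\subseteq A$ of at most $b-1$ vertices, embedded at the start of that round, such that $J\cup\{x\}$ has a common neighbor in $H$ and, at that time,
\[
|W(J)|\geq t_{|J|}\qquad\text{and}\qquad\varphi(x)\in\Low(W(J)).
\]
\end{Def}

\begin{Lemma}\label{robust}
With probability at least $1-2^{-n}$, for every $W\subseteq V$ there are fewer than $\delta n$ $W$-exceptional placements during the whole run.
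\end{Lemma}
\begin{proof}
Fix $W$, and condition on the run up to a given placement. There are at most $D2^D$ choices for $J$, and by Lemma~\ref{low} each of them makes at most $m/t_{b-1}$ images exceptional. By Lemma~\ref{valid} and \eqref{eps}, the placement is $W$-exceptional with conditional probability at most
\[
\frac{D2^D\,m/t_{b-1}}{t_a/2}=\frac{D2^{D+1}\eps}{\delta^2}\leq8^{-1/\delta}.
\]
There are at most $n$ placements, so the probability that at least $\delta n$ of them are $W$-exceptional is at most $2^n(8^{-1/\delta})^{\delta n}=4^{-n}$. Now sum over the $2^n$ choices of $W$.
\end{proof}

Our last lemma says that a small common neighborhood can always be traced back to an exceptional placement or to a pinned vertex.

\begin{Lemma}\label{chain}
Let $W\subseteq V$ with $|W|\geq\delta n$. At the start of some round, let $J\subseteq A$ be a set of at most $b$ embedded vertices with a common neighbor in $H$. Suppose that no vertex of $J$ owes its current image to a $W$-exceptional placement.
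\begin{itemize}
\item[(i)] If no vertex of $J$ is pinned, then $|W(J)|\geq p^{|J|}|W|\geq t_{|J|}$.
\item[(ii)] If $J$ contains a pinned vertex with image $w$ and $|N(w)\cap W|\geq t_1$, then $|W(J)|\geq p^{|J|-1}|N(w)\cap W|\geq t_{|J|}$.
\end{itemize}
\end{Lemma}
\begin{proof}
List $J$ as $x_1,\dots,x_k$ in the order in which these vertices received their current images, and let $J_i=\{x_1,\dots,x_i\}$. If $J$ contains a pinned vertex, then it is $x_1$, since all vertices of $A$ within distance $2$ of it were discarded when it was pinned.

Suppose that $x_{i+1}$ is not pinned and that $|W(J_i)|\geq t_i$. When $x_{i+1}$ was placed, the vertices of $J_i$ already had their current images. That placement was not $W$-exceptional, so $|W(J_{i+1})|\geq p|W(J_i)|\geq t_{i+1}$. Both parts follow by induction, starting from $i=0$ in (i) and from $i=1$ in (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{final}

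It remains to show that the algorithm does not abort. We will charge almost every repair to an exceptional placement, with respect to one of only three sets.

\main*

\begin{proof}
Consider a run for which the conclusion of Lemma~\ref{robust} holds. By Lemma~\ref{counts} it terminates. Let $F^*$ be the set of fresh vertices at the end, and let $f,s,r$ be the final values of the counters. Then $|F^*|\geq\delta n$, and $F^*\subseteq F$ at all times.

The algorithm does not abort in Step 5(a). Indeed, in that case we would have $|T|\geq\delta n$ and $T(N_H(y))=\varnothing$ for all $y\in S$. By Lemma~\ref{chain}(i), every $y\in S$ would have a neighbor whose placement is $T$-exceptional. The sets $N_H(y)$ are disjoint, so there would be at least $|S|\geq\delta n$ such placements, a contradiction.

\begin{Cl}\label{cf}
$f\leq4\delta n$.
\end{Cl}
Consider a failure, with $u$ the vertex fixed in Step 3. Recall that $|J_u|\leq\max\{a,b-1\}$, which is at most $b$ and at most $a+b-1$. There are three cases.

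Suppose first that $u$ is adjacent to a critical vertex. This vertex belongs to $J_u$, and its image has at least $cpn\geq2t_1$ neighbors. By Lemma~\ref{counts}(iii),
\[
|V(J_u)|\leq|C_u|+|P|<2t_{|J_u|}\leq cp^{|J_u|}n.
\]
By Lemma~\ref{chain}(ii), some vertex of $J_u$ owes its image to a $V$-exceptional placement, and the failure undoes this placement. So there are fewer than $\delta n$ failures of this kind.

Suppose next that $u$ is not adjacent to a critical vertex, and that $J_u$ contains a pinned vertex whose image $w$ satisfies $|N(w)\cap F^*|<t_1$. Then $w$ is blamed, and $w\in\Low(F^*)$ because $t_1\leq p|F^*|$. By Lemmas~\ref{low} and~\ref{counts}(i), the number of such failures is at most
\[
M\,|\Low(F^*)|\leq\frac{2\delta^2n^2}{m}\cdot\frac{m}{\delta n}=2\delta n.
\]

In the remaining case we have $|F^*(J_u)|\leq|F(J_u)|=|C_u|<t_{|J_u|}$. Either $J_u$ has no pinned vertex, or the image of its pinned vertex has at least $t_1$ neighbors in $F^*$. By Lemma~\ref{chain}, the failure undoes an $F^*$-exceptional placement. This happens fewer than $\delta n$ times, and the claim follows.

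\begin{Cl}\label{cs}
$s\leq\delta n$.
\end{Cl}
Consider an execution of Step 5(b), and let $y\in S$. The images of the neighbors of $y$ have no common neighbor in $T$. After $L\setminus T$ is removed from $F$ we have $F\subseteq T$, so they have no common neighbor in $F^*$ either. By Lemma~\ref{chain}(i), one of them comes from an $F^*$-exceptional placement, which is undone in this step. Since the sets $N_H(y)$ are disjoint, the step undoes at least $|S|$ such placements. Summing over all executions proves the claim.

\begin{Cl}\label{cr}
$r\leq\delta n+D(D+2)f$.
\end{Cl}
Let $T^*$ be the union of the sets $T$ over all executions of Step 5(c). A vertex of $G$ can appear in a further set $T$ only after the vertex pinned onto it has been discarded. This requires an eviction, and each eviction discards one vertex. By Lemma~\ref{counts}, we get $r\leq|T^*|+D(D+2)f$.

Suppose that $|T^*|\geq\delta n$. Let $Y'$ be the set of those $y\in Y$ which belong to $S$ in every execution of Step 5(c), and none of whose neighbors is ever discarded. In each execution we have $|Y\setminus S|=|T|-1$, and each discarded vertex has at most one neighbor in $Y$. Hence, by Lemma~\ref{counts}(ii) and \eqref{budget},
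\[
|Y'|\geq\gamma n-r-28D^4\delta n\geq\delta n.
\]
The neighbors of a vertex $y\in Y'$ have the same images in all executions of Step 5(c), and these images have no common neighbor in any of the sets $T$. Thus $T^*(N_H(y))=\varnothing$. By Lemma~\ref{chain}(i), each $y\in Y'$ has a neighbor whose placement is $T^*$-exceptional. This gives at least $\delta n$ such placements, a contradiction. So $|T^*|<\delta n$, which proves the claim.

\medskip
Combining the three claims, and using $D\geq2$, we obtain
\[
f+s+r\leq\big(6+4D(D+2)\big)\delta n\leq10D^2\delta n.
\]
So the algorithm does not abort in Step 2 either. It therefore stops by finding a perfect matching in Step 5. By Lemma~\ref{valid}, at that moment $\varphi$ is an embedding of $H-Y$. As $Y$ is independent, the matching extends it to an embedding of $H$ into $G$.
\end{proof}

\end{document}
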